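\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\title{Algebraic Geometry over Free Lie Algebras:\\ Finite Presentability of Coordinate Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{expl}[lem]{Example}

\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\ho}{\mathbin{\widehat{\otimes}}}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a free Lie algebra of finite rank $r\ge 2$ over a finite field. We prove that the coordinate algebra of every irreducible algebraic set over $F$, and more generally every finitely generated fully residually free Lie algebra over this field,
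\begin{enumerate}
\item is finitely presented;
\item has cohomological dimension at most two and a coherent enveloping algebra.
\end{enumerate}
The first statement is the Lie counterpart of the theorem of Kharlampovich--Myasnikov and Sela on limit groups. It fails over infinite fields. We also show that the universal theory of $F$ is undecidable over every field, with or without constants.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:1}

Daniyarova, Kazachkov and Remeslennikov \cite{DKR} described the coordinate algebras of irreducible algebraic sets over a free metabelian Lie algebra over a finite field, and proved that its universal theory is decidable. The present paper studies coordinate algebras and decidability for the absolutely free Lie algebra $F$.

Earlier work on $F$ deals with algebraic sets lying in a finite-dimensional subspace \cite{DR}, with particular linear equations \cite{RS,AS}, and with undecidability of equations in rank at least three \cite{KM}; see also \cite{Kaz}. To our knowledge no finiteness theorem was available for arbitrary irreducible sets. For free groups the basic such theorem says that coordinate groups of irreducible sets are finitely presented \cite{KM98,Se}. Those proofs use the Makanin--Razborov process or actions on real trees. We prove the Lie analogue by a different method, working in the enveloping algebra $U(L)$.

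Section \ref{sec:2} collects the tools. The main one is microlocalisation, which turns $U(L)$ into a valued skew field. This construction is due to Cohn \cite{Co61} and was developed in \cite{vdE,AVV,Li}.

Section \ref{sec:3} contains the core of the argument. A homomorphism $L\to F$ lets us use Fox derivatives to estimate the universal derivation of $L$ from below. The estimate shows that the leading terms of the syzygies of a matrix over $U(L)$ are stable under differentiation in all but finitely many variables. Hilbert's basis theorem then applies, and a computation with Koszul complexes converts finitely many syzygies into finitely many Lie relations. The use of skew fields to prove coherence has a precedent for group algebras in \cite{JL}. The Koszul computation is modelled on the fact that high truncations of a graded module have linear resolutions \cite{EG}.

The main theorems are stated and proved in Section \ref{sec:4}. They show that:
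\begin{itemize}
\item a finitely generated fully residually free Lie algebra over a finite field is finitely presented, has cohomological dimension at most two, and has a coherent enveloping algebra;
\item over any field, systems of linear equations over $F$ are undecidable already in rank two, and so is the universal theory of $F$ without constants.
\end{itemize}

Section \ref{sec:5} turns to irreducible algebraic sets $Y\subseteq F^n$ over a finite field. There we prove that:
\begin{itemize}
\item the radical of $Y$ is a finitely generated ideal;
\item its abelianisation is a stably free module of rank at most $n$, and the rank equals $n$ only when $Y$ is a point.
\end{itemize}
We do not list all coordinate algebras. We neither assume nor prove that $F$ is equationally Noetherian.

\section{Algebraic Sets and Enveloping Algebras}\label{sec:2}

Throughout, $F$ is the free Lie algebra with basis $a_1,\dots,a_r$, $r\ge2$, over a field $k$. The field is arbitrary unless stated otherwise. Modules are right modules, and matrices act on columns from the left. We use standard facts on free Lie algebras from \cite{Bah,Reu}.

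\subsection{Discrimination}

Let $F[x]$ be the free Lie algebra on $a_1,\dots,a_r,x_1,\dots,x_n$. An \emph{algebraic set} $Y\subseteq F^n$ is the set of common zeros of a subset of $F[x]$. Its \emph{radical} $\Rad(Y)$ is the ideal of all elements vanishing on $Y$, and its \emph{coordinate algebra} is $\Gamma(Y)=F[x]/\Rad(Y)$. Points of $Y$ correspond to $F$-homomorphisms $\Gamma(Y)\to F$, that is, to homomorphisms fixing each $a_i$. A non-empty algebraic set is \emph{irreducible} if it is not a finite union of proper algebraic subsets.

\begin{defn}
A Lie algebra $L$ is \emph{linearly discriminated by $F$} if for every finite-dimensional subspace $W\subseteq L$ some homomorphism $L\to F$ is injective on $W$.
\end{defn}

If $k$ is finite, this says exactly that $L$ is fully residually free. The next lemma is standard; see \cite{DMR}.

\begin{lem}\label{lem:irr}
Let $k$ be finite. A non-empty algebraic set $Y$ is irreducible if and only if $\Gamma(Y)$ is linearly discriminated by $F$ by means of $F$-homomorphisms.
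\end{lem}

\begin{proof}
Non-zero elements of $\Gamma(Y)$ define proper algebraic subsets of $Y$, and every proper algebraic subset lies in one of these. So $Y$ is irreducible if and only if any finitely many non-zero elements are simultaneously non-zero at some point of $Y$. Finite-dimensional subspaces are finite sets.
\end{proof}

\subsection{The Standard Filtration}

Let $L$ be a Lie algebra. Write $U=U(L)$, $I$ for the augmentation ideal and $\Delta$ for the coproduct. Let $U_m$ be the span of the products of at most $m$ elements of $L$, with $U_m=0$ for $m<0$. By the Poincar\'e--Birkhoff--Witt (PBW) theorem, $\gr U$ is the polynomial ring $S=S(L)=\bigoplus S^m$.

We write $\nu(u)$ for the filtration degree of $u$, with $\nu(0)=-\infty$, and $\sigma(u)$ for its leading term. The degree of a vector or matrix is the maximal degree of its entries. The leading term of a vector is its class in that degree. For a submodule $Q\subseteq U^m$, the leading terms of its elements span a graded submodule $\gr Q$ of the free $S$-module of rank $m$.

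Given a subspace $X\subseteq L$, put
$$X_{-1}=0,\qquad X_0=X,\qquad X_{j+1}=X_j+[X_j,X_j]\quad(j\ge0).$$

\begin{lem}\label{lem:koszul}
For $m,j\ge0$ we have $XU_{m+j}\cap U_{m+1}=X_jU_m$.
\end{lem}

\begin{proof}
By induction $X_j\subseteq XU_j$, which gives one inclusion. For the other, let $V\subseteq L$ be a subspace with basis $(y_i)$. Suppose that $w=\sum y_iu_i$ lies in $U_l$, where $u_i\in U_l$ and $l\ge1$. The classes $\bar u_i\in S^l$ satisfy $\sum y_i\bar u_i=0$. Syzygies between variables are generated by the Koszul syzygies, so
$$w\in\sum (y_iy_{i'}-y_{i'}y_i)U_{l-1}+VU_{l-1}=(V+[V,V])U_{l-1}.$$
Apply this for $l=m+j,\dots,m+1$.
\end{proof}

\subsection{Microlocalisation}

A \emph{complete filtered ring} has an increasing $\mathbb Z$-filtration which is exhaustive, separated and complete.

\begin{prop}[\cite{vdE,AVV}]\label{prop:micro}
Let $\Sigma$ be a multiplicative set of non-zero homogeneous elements of $S$. There is a complete filtered ring $E_\Sigma\supseteq U$ with $\gr E_\Sigma=\Sigma^{-1}S$, in which the fractions $u^{-1}v$ with $u,v\in U$ and $\sigma(u)\in\Sigma$ are dense.

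Let $\alpha:U\to B$ be a filtered homomorphism to a complete filtered ring. If $\alpha(u)$ has an inverse of degree at most $-\nu(u)$ whenever $\sigma(u)\in\Sigma$, then $\alpha$ extends uniquely to a filtered homomorphism $E_\Sigma\to B$.
\end{prop}

No Noetherian hypothesis is involved. One localises the Rees ring of $U$ modulo each power of its parameter $\hbar$. The Ore condition holds there because commutation with any element is a nilpotent operator. One then takes the graded inverse limit and puts $\hbar=1$.

An element of $E_\Sigma$ with invertible leading term is invertible. Hence $E_\Sigma\subseteq E_{\Sigma'}$ whenever $\Sigma^{-1}S\subseteq\Sigma'^{-1}S$. Inverting all non-zero homogeneous elements gives a skew field $E$. It contains each $E_\Sigma$ as a closed subring with the induced filtration. We extend $\nu$ and $\sigma$ to $E$ and put $E_{\le m}=\{e:\nu(e)\le m\}$.

\medskip\noindent\textbf{Notation.} For a non-zero homogeneous $f\in S$, the ring $E_f$ is obtained by inverting the powers of $f$. The ring $E_{(f)}$ is obtained by inverting all non-zero homogeneous polynomials coprime to $f$. Thus $E_1=U$. We write $D$ for the skew subfield of $E$ generated by $U$.

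\begin{lem}\label{lem:rings}\leavevmode
\begin{enumerate}
\item[(a)] Let $\Sigma^{-1}S=\bigcap_i\Sigma_i^{-1}S$ and $m\in\mathbb Z\cup\{-\infty\}$. If $e\in E_{\Sigma_i}+E_{\le m}$ for all $i$, then $e\in E_\Sigma+E_{\le m}$.
\item[(b)] Every element of $D$ lies in some $E_h$. Every element of $D\cap E_{(f)}$ lies in some $E_g$ with $g$ coprime to $f$.
\item[(c)] The ring $E_{(f)}$ is a left and right principal ideal domain.
\end{enumerate}
\end{lem}

\begin{proof}
(a) If $\nu(e)>m$, then $\sigma(e)\in\Sigma^{-1}S$. Subtract an element of $E_\Sigma$ with this leading term and repeat. For $m=-\infty$ use completeness.

(b) The directed union of the rings $E_h$ is a skew field, so it contains $D$. By (a), $E_h\cap E_{(f)}=E_g$, where $g$ is the product of the prime factors of $h$ that do not divide $f$.

(c) A non-zero homogeneous element of $\gr E_{(f)}$ is a unit times a monomial in the prime factors of $f$. Two coprime non-constant monomials $b,c$ generate the unit ideal. Indeed, we may multiply $b$ by the prime factors of $f$ dividing neither of them, and then $b^{\deg c}+c^{\deg b}$ is homogeneous and coprime to $f$. So every homogeneous ideal of $\gr E_{(f)}$ is principal. By successive approximation, a one-sided ideal of $E_{(f)}$ is generated by any of its elements whose leading term generates the ideal of leading terms.
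\end{proof}

For a vector space $V$ with basis $(e_\alpha)$, let $E_\Sigma\ho V$ be the completion of $E_\Sigma\otimes_kV$ for the filtration of the first factor. Its elements are the sums $\sum c_\alpha\otimes e_\alpha$ with $\nu(c_\alpha)\to-\infty$. In particular $E_\Sigma\ho U$ is a complete filtered ring. Using a PBW basis of $U$, define the \emph{total degree}
$$\Big|\sum c_\alpha\otimes e_\alpha\Big|=\sup_\alpha\big(\nu(c_\alpha)+\nu(e_\alpha)\big).$$
It satisfies $|\xi\eta|\le|\xi|+|\eta|$, and each set $\{|\xi|\le m\}$ is a closed subspace.

For $0\ne u\in U$ we have $\Delta u=(u\otimes1)(1-\epsilon)$, where $\epsilon\in E_{\le-1}\otimes U$ and $|\epsilon|\le0$. Thus $\Delta u$ is inverted by a geometric series. By Proposition \ref{prop:micro}, $\Delta$ extends to a homomorphism $E\to E\ho U$, and density gives
\begin{equation}\label{eq:delta}
\Delta(E_\Sigma)\subseteq E_\Sigma\ho U,\qquad |\Delta e|\le\nu(e).
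\end{equation}
For a linear functional $\psi$ on $U$ put $\psi*e=(1\otimes\psi)\Delta e$. By \eqref{eq:delta}, this operator preserves every $E_\Sigma$.

\begin{lem}\label{lem:conv}
Let the subspace $X$ generate $L$. For each $g\in D$ there is a constant $C_g$ such that
$$\nu\big(\psi*(ge)-g(\psi*e)\big)\le\nu(e)-m+C_g$$
for all $e\in E$, all $m\ge0$ and all $\psi$ vanishing on $XU_m$.
\end{lem}

\begin{proof}
Consider those $g\in E$ for which $\Delta g-g\otimes1$ is a finite sum of terms $(g'\otimes y)\Delta g''$, with $y\in X$ and $g',g''\in E$. They include $k$ and $X$. They form a skew subfield, because
\begin{align*}
\Delta(gh)-gh\otimes1&=(\Delta g-g\otimes1)\Delta h+(g\otimes1)(\Delta h-h\otimes1),\\
\Delta(g^{-1})-g^{-1}\otimes1&=-(g^{-1}\otimes1)(\Delta g-g\otimes1)\Delta(g^{-1}).
\end{align*}
So every $g\in D$ has such an expression. It yields
$$\psi*(ge)-g(\psi*e)=\sum g'\big(\psi_y*(g''e)\big),\qquad\psi_y(u)=\psi(yu).$$
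Since $\psi_y$ vanishes on $U_m$, \eqref{eq:delta} gives $\nu(\psi_y*(g''e))<\nu(g''e)-m$.
\end{proof}

\subsection{The Free Algebra}

The augmentation ideal $I_F$ of $U(F)$ is a free module on $a_1,\dots,a_r$. For $w\in I_F$ write $w=\sum a_i\,\partial_iw$. The column $\partial w$ of \emph{Fox derivatives} depends $U(F)$-linearly on $w$. We denote the right adjoint action by a dot, so that $y\cdot z=[y,z]$ for Lie elements.

The following lemma is used only in the proof of undecidability.

\begin{lem}\label{lem:summand}
For every $m$ there are Lie polynomials $y_1(a,b),\dots,y_m(a,b)$ with integer coefficients and the following property. For any non-commuting $a,b\in F$, their values freely generate a subalgebra $H_0$ which is a direct summand of the $H_0$-module $F$.
\end{lem}

\begin{proof}
The elements $a,b$ freely generate a subalgebra $H$. The words $w_i=a^2b^iab^{m+1-i}$, $1\le i\le m$, are Lyndon--Shirshov words. Let $y_i$ be the standard bracketing of $w_i$, so that $y_i\in[H,H]$ has leading word $w_i$. It suffices to show that $H/H_0$ and $F/H$ are free $U(H_0)$-modules. We use the fact that submodules of free modules over a free associative algebra are free \cite{Co06}.

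Distinct occurrences of the $w_i$ in a word cannot overlap. So a word which is not a product of the $w_i$ has a unique form $uvu'$, where $u,u'$ are such products and the non-empty word $v$ neither begins nor ends with a $w_i$. Comparing leading words, we see that the $y_i$ are free generators and that $U(H)/U(H_0)$ is a free $U(H_0)$-bimodule. A free bimodule is free under the adjoint action. Hence so is its submodule $H/H_0$.

Now filter $F$ by word length. Choose a basis of $ka+kb$ whose highest homogeneous components $\bar a,\bar b$ are linearly independent. They freely generate $\bar H=\gr H$. Let $T=\deg\bar a+\deg\bar b$, and let $R$ be the sum of the homogeneous components of $F$ of degree at least $T$. Then $\gr H_0\subseteq[\bar H,\bar H]\subseteq R$.

We claim that $\partial\bar a$ and $\partial\bar b$ are independent over the Ore domain $U(F/R)$. A non-trivial relation $(\partial\bar a)u=(\partial\bar b)v$ gives $\bar au=\bar bv\ne0$. So in the skew field of fractions $(\partial\bar a)\bar a^{-1}=(\partial\bar b)\bar b^{-1}$. Calling this column $\xi$, we get
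$$\partial[\bar a,\bar b]=(\partial\bar a)\bar b-(\partial\bar b)\bar a=\xi[\bar a,\bar b]=0.$$
But $\partial[\bar a,\bar b]$ is non-zero and homogeneous of degree $T-1$, and $U(F)\to U(F/R)$ is injective in that degree. This proves the claim.

By the claim, the graded module $M=I_F/(\bar aU(F)+\bar bU(F))$ satisfies
$$\Tor_1^{U(R)}(M,k)=\Tor_1^{U(F)}(M,U(F/R))=0.$$
So $M$ is free over $U(R)$, and hence over $U(\gr H_0)$. By PBW the $\bar H$-module $F/\bar H=\gr(F/H)$ embeds in $M$, so it is graded free over $U(\gr H_0)$. A homogeneous basis lifts to a basis of $F/H$ over $U(H_0)$.
\end{proof}

\section{The Universal Derivation and Syzygies}\label{sec:3}

In this section $L\ne0$ is finitely generated and linearly discriminated by $F$. Fix a finite-dimensional generating subspace $X$, and write a basis of it as a row $y=(y_1,\dots,y_s)$. Put $\Omega=I\otimes_UE$ and define
\begin{align*}
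d&:I\to\Omega,&dw&=w\otimes1,\\
\mu&:\Omega\to E,&\mu(w\otimes e)&=we,\\
\pi&:E^s\to\Omega,&\pi v&=\textstyle\sum(dy_i)v_i.
\end{align*}
The map $\pi$ is onto, and $\mu\pi v=yv$. Note that $\Omega$ is obtained from $I\otimes_UD$ by extension of scalars.

We first choose two systems of coordinates on $\Omega$ with coprime denominators.

\begin{lem}\label{lem:charts}
There are coprime non-zero homogeneous $f,g\in S$ and $E$-linear sections $\rho,\rho':\Omega\to E^s$ of $\pi$ such that the matrices of $\rho\pi$ and $\rho'\pi$ have entries in $D\cap E_f$ and $D\cap E_g$ respectively.
\end{lem}

\begin{proof}
Take any section of $D^s\to I\otimes_UD$ and extend scalars to obtain $\rho$. Lemma \ref{lem:rings}(b) provides $f$.

The principal ideal domain $B=E_{(f)}$ is an Ore domain, and its skew field of fractions in $E$ contains $D$. Hence $b\rho\pi$ has entries in $B$ for some non-zero $b\in B$. The map $b\rho$ embeds the $B$-module $\pi(B^s)$ in $B^s$, so this module is free. Choose a matrix $P$ over $B$ such that $\pi$ maps its columns to a basis. Columns in $B^s$ that are independent over $B$ stay independent over $E$. So this basis is also an $E$-basis of $\Omega$. We have $\pi=\pi PP'$ and $P'P=1$ for a matrix $P'$ over $B$.

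By density, there is a matrix $P_1$ over $D\cap B$ with $\nu(P'P_1-1)<0$. Then $P'P_1$ is invertible over $B$, and $\pi P_1=\pi P(P'P_1)$. We may therefore assume that $P$ has entries in $D\cap B$. Our basis now lies in $I\otimes_UD$, so $P'$ also has entries in $D\cap B$. Define $\rho'(\pi Pv)=Pv$. Then $\rho'\pi=PP'$, and Lemma \ref{lem:rings}(b) provides $g$.
\end{proof}

Fix these data and let $G$ be the matrix of $\rho'\pi$. Then
\begin{equation}\label{eq:charts}
\rho(dI)\subseteq E_f^s,\qquad\rho'(dI)\subseteq E_g^s,\qquad\rho'=G\rho,\qquad\pi G=\pi.
\end{equation}
For $q\in\Omega$ put $\nu(q)=\nu(\rho q)$.

A homomorphism $\varphi:L\to F$ induces maps on enveloping and symmetric algebras. Suppose that $\varphi(h)\ne0$ for a homogeneous $h\in S$. By Proposition \ref{prop:micro}, $\varphi$ extends to a filtered homomorphism from $E_h$ to the ring $E_{\varphi(h)}$ constructed from $F$. These extensions agree when $h$ is replaced by a multiple.

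\begin{lem}\label{lem:spec}
Suppose that $\sum(dw_i)q_i=0$, where $w_i\in I$ and $q_i\in D$. There is a non-zero homogeneous $h$ such that all $q_i$ lie in $E_h$ and
$$\sum(\partial\varphi(w_i))\,\varphi(q_i)=0$$
for every $\varphi:L\to F$ with $\varphi(h)\ne0$.
\end{lem}

\begin{proof}
The relation holds in $I\otimes_UD$. Since $D$ lies in the directed union of the rings $E_h$, it holds in some $I\otimes_UE_h$. Apply the map $w\otimes e\mapsto(\partial\varphi(w))\varphi(e)$.
\end{proof}

The next lemma is the only step of this section that uses discrimination.

\begin{lem}\label{lem:unit}
There is an integer $N$ for which no $v\in E_f^s$ and $v'\in E_g^s$ satisfy
$$\nu(v'-Gv)\le-N\quad\text{and}\quad\nu(yv-1)<0.$$
\end{lem}

\begin{proof}
Apply Lemma \ref{lem:spec} to the $s$ relations $\pi G=\pi$, choosing a common $h$ divisible by $fg$. Take a finite-dimensional subspace $W$ with $h\in S(W)$, and a homomorphism $\varphi:L\to F$ injective on $W$. Then $\varphi(h)\ne0$, and $\varphi(f)$ and $\varphi(g)$ are coprime.

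Let $\Xi$ be the matrix over $U(F)$ with columns $\partial\varphi(y_i)$, and let $a=(a_1,\dots,a_r)$. Then
$$a\,\Xi=\varphi(y),\qquad\Xi\,\varphi(G)=\Xi.$$
Choose $N\ge\nu(\Xi)+2$ and suppose that $v,v'$ exist. The column
$$\Xi\varphi(v')-\Xi\varphi(v)=\Xi\,\varphi(v'-Gv)$$
has degree at most $-2$. The entries of $\Xi\varphi(v)$ lie in $E_{\varphi(f)}$, and those of $\Xi\varphi(v')$ lie in $E_{\varphi(g)}$. By Lemma \ref{lem:rings}(a) for $F$, we have $\Xi\varphi(v)=u+\epsilon$ with $u\in U(F)^r$ and $\nu(\epsilon)\le-2$. Therefore
$$1-au=\varphi(1-yv)+a\epsilon$$
has negative degree. It lies in $U(F)$, so it is zero. This is impossible, since $au\in I_F$.
\end{proof}

We deduce the lower estimate for $d$.

\begin{lem}\label{lem:proper}
For every integer $C$ there is a finite-dimensional subspace $W\subseteq L$ with the following property. If $n\ge1$, $w\in I\cap U_n$ and $\nu(dw)\le n+C$, then $w\in U_{n-1}+WU_{n-1}$.
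\end{lem}

\begin{proof}
We show that $w\in U_{n-1}+XU_{n+c}$ for some $c\ge0$ independent of $n$ and $w$. By Lemma \ref{lem:koszul}, $W=X_{c+1}$ then suffices.

If the inclusion fails, there is a functional $\psi$ on $U$ which vanishes on $U_{n-1}+XU_{n+c}$ and has $\psi(w)=1$. Since $\Delta w\in1\otimes w+U\otimes U_{n-1}$, we have $\psi*w=1$. Put $e=\rho(dw)$, so that $ye=w$ and $\nu(e)\le n+C$. By \eqref{eq:charts},
$$v=\psi*e\in E_f^s,\qquad v'=\psi*(Ge)\in E_g^s.$$
Apply Lemma \ref{lem:conv} to the entries of $G$ and $y$. It gives a constant $C'$, depending only on these entries, such that
$$\nu(v'-Gv)\le C+C'-c,\qquad\nu(1-yv)\le C+C'-c.$$
For large $c$ this contradicts Lemma \ref{lem:unit}.
\end{proof}

Define $\Omega\ho V$ in the same way as $E\ho V$. The space $\Omega\ho U$ is a right $E\ho U$-module, with a commuting left action of $U$ on the second factor. It also has a total degree, defined as before. Put
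$$\delta:U\to\Omega\ho U,\qquad\delta u=(d\otimes1)(\Delta u-1\otimes u).$$
This makes sense because $\Delta u-1\otimes u\in I\otimes U$. Since $d$ is $U$-linear, for elements or matrices $A,B$ over $U$ we have
\begin{equation}\label{eq:leibniz}
\delta(AB)=(\delta A)(\Delta B)+A(\delta B).
\end{equation}

\begin{prop}\label{prop:syz}
Let $Q\subseteq U^m$ be the kernel of a finite matrix $A$ over $U$. Then $\gr Q$ is a finitely generated $S$-module.
\end{prop}

\begin{proof}
Assume that $Q\ne0$. Let $J$ be a matrix whose columns lie in $Q$ and form a basis of the $E$-span of $Q$. Let $J'$ be a left inverse of $J$ over $E$. For $0\ne p\in Q$ put $l=\nu(p)$ and $z=J'p$, so that $p=Jz$. By \eqref{eq:leibniz},
$$(\delta A)(\Delta p)+A(\delta p)=0,\qquad(\delta A)(\Delta J)+A(\delta J)=0.$$
Multiply the second equation by $\Delta z$ on the right and subtract. This gives
\begin{equation}\label{eq:key}
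A\big(\delta p-(\delta J)(\Delta z)\big)=0.
\end{equation}
By \eqref{eq:delta}, $|(\delta J)(\Delta z)|\le l+C$ for a constant $C$ independent of $p$. Let $W$ be given by Lemma \ref{lem:proper} for this $C$.

Take $n\ge1$ and a linear functional $\chi$ on $S^n$ that vanishes on $WS^{n-1}$. By the choice of $W$, there is a $k$-linear functional $\lambda$ on $\Omega$ such that
$$\lambda(q)=0\ \text{ if }\nu(q)\le n+C,\qquad\lambda(dw)=\chi(w+U_{n-1})\ \text{ for }w\in I\cap U_n.$$
By the first condition, $\lambda\otimes1$ maps $\Omega\ho U$ to $U$. It commutes with the left action of $U$. So \eqref{eq:key} shows that
$$p'=(\lambda\otimes1)\delta p-(\lambda\otimes1)\big((\delta J)(\Delta z)\big)\in Q.$$
The second term has degree less than $l-n$, by the bound on its total degree. For the first term, note that the entries of $\Delta p-1\otimes p$ lie in $\sum_{i\ge1}(I\cap U_i)\otimes U_{l-i}$. The summands with $i<n$ are killed by $\lambda d\otimes1$, and those with $i>n$ contribute in degree less than $l-n$. Hence $\nu(p')\le l-n$, and the class of $p'$ in that degree is
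$$(\chi\otimes1)\Delta_S\,\sigma(p).$$
Here $\Delta_S$ is the coproduct of $S$, and $\chi$ is extended by zero to the other degrees. So $\gr Q$ is stable under all the operators $(\chi\otimes1)\Delta_S$.

Write $S=S(W)[t_1,t_2,\dots]$, where the $t_i$ form a basis of a complement to $W$. If $\chi$ extracts the coefficient of a monomial $t^\alpha$, our operator is the Hasse derivative
$$ct^\gamma\mapsto\binom\gamma\alpha ct^{\gamma-\alpha},\qquad c\in S(W).$$
Let $\sum c_\gamma t^\gamma\in\gr Q$, where the $c_\gamma$ are columns over $S(W)$. If $t^\alpha$ has maximal degree among the monomials that occur, the corresponding derivative is $c_\alpha$. Thus $c_\alpha\in\gr Q$. Subtracting $c_\alpha t^\alpha$ and repeating, we see that $\gr Q$ is generated by columns over $S(W)$. The ring $S(W)$ is Noetherian.
\end{proof}

Filter $I=XU$ by the subspaces $XU_m$, and let $K$ be the kernel of $y:U^s\to I$. Then
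$$\gr I=\bigoplus_{m\ge0}XU_m/XU_{m-1}=(X\otimes S)/\gr K.$$
By Proposition \ref{prop:syz}, this $S$-module is finitely presented. The next proof uses nothing else about $L$.

\begin{prop}\label{prop:fp}
The Lie algebra $L$ is finitely presented.
\end{prop}

\begin{proof}
For $j\ge0$ consider the quotient of the Koszul complexes of $X_j$ and $X_{j-1}$:
$$C_j^i=(\Lambda^iX_j/\Lambda^iX_{j-1})\otimes S,\qquad\kappa:C_j^i\to C_j^{i-1}.$$
Grade it by degree in $S$, so that $\kappa$ raises degree by one. Our signs are
$$\kappa(u\wedge v)=u\otimes v-v\otimes u,\qquad\kappa(u\wedge v\wedge w)=\sum_{\rm cyclic}(u\wedge v)\otimes w.$$
Both Koszul complexes are resolutions. Hence the quotient is exact at $C_j^2$, and $\kappa C_j^2$ is the kernel of the multiplication map $C_j^1\to S/X_{j-1}S$.

The inclusions $X_j\subseteq XU_j$ induce $S$-linear maps $\tau_j:C_j^1\to\gr I$. Put $R_j=\ker\tau_j$. We claim that
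\begin{equation}\label{eq:R}
R_j\subseteq\kappa C_j^2.
\end{equation}
Suppose that $\sum z_i\otimes c_i$ represents an element of $R_j$, with $z_i\in X_j$ and $c_i\in S^m$. Lift $c_i$ to $u_i\in U_m$. Then $\sum z_iu_i\in XU_{m+j-1}\cap U_{m+1}$. This space equals $X_{j-1}U_m$ for $j\ge1$, by Lemma \ref{lem:koszul}, and lies in $U_m$ for $j=0$. In both cases $\sum z_ic_i\in X_{j-1}S$, which proves \eqref{eq:R}. In particular $R_j$ vanishes in degree zero.

The bracket induces a degree-preserving surjection $\beta:C_j^2\to C_{j+1}^1$ with $\tau_{j+1}\beta=\tau_j\kappa$. Therefore $R_{j+1}=\beta(\kappa^{-1}R_j)$. Suppose that $R_j$ is generated in degrees at most $e$. By \eqref{eq:R} and exactness, $R_{j+1}$ is generated by $\beta\kappa C_j^3$ and by elements of degree at most $e-1$. The module $\beta\kappa C_j^3$ is generated in degree one, and $R_0=\gr K$ is finitely generated. So there is $l$ such that
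\begin{equation}\label{eq:linear}
R_{j+1}=\beta\kappa C_j^3\qquad\text{for all }j\ge l.
\end{equation}

Write $[\omega]\in L$ for the image of $\omega\in\Lambda^2L$ under the bracket, and put
$$\Jac(u\wedge v\wedge w)=\sum_{\rm cyclic}[u,v]\wedge w.$$
Let $j\ge l$, and let $\omega\in\Lambda^2X_{j+1}$ satisfy $[\omega]\in X_{j+1}$. Its class in $C_{j+1}^2$ is killed by $\beta$, so $\kappa\omega\in R_{j+1}$. By \eqref{eq:linear}, there is $\eta\in\Lambda^3X_j$ with
$$\kappa\omega=\beta\kappa\eta=\kappa(\Jac\eta)\quad\text{in }C_{j+1}^1.$$
The map $\kappa$ is injective on the degree zero part of $C_{j+1}^2$. Hence
\begin{equation}\label{eq:jacobi}
\omega\in\Jac(\Lambda^3X_j)+\Lambda^2X_j.
\end{equation}

Let $T$ be the Lie algebra generated by a copy $\iota(X_{l+1})$ of the vector space $X_{l+1}$, with relations $[\iota u,\iota v]=\iota[u,v]$ for $u,v\in X_l$. It is finitely presented and maps naturally to $L$.

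Suppose that $j\ge l$ and that $\iota$ has been extended to a linear map $X_{j+1}\to T$ preserving brackets of elements of $X_j$. For $\omega$ as above, \eqref{eq:jacobi} and the Jacobi identity in $T$ give $[(\Lambda^2\iota)\omega]=\iota[\omega]$. So the rule
$$u+[\omega']\mapsto\iota u+[(\Lambda^2\iota)\omega'],\qquad u\in X_{j+1},\ \omega'\in\Lambda^2X_{j+1},$$
is a well-defined extension of $\iota$ to $X_{j+2}$. It preserves brackets of elements of $X_{j+1}$.

By induction we obtain a homomorphism $\iota:L\to T$. It is onto, and its composite with $T\to L$ is the identity. Hence $L\cong T$.
\end{proof}

We now turn to homological properties.

\begin{lem}\label{lem:res}
The module $I$ has a finite resolution by finitely generated free modules, and $\Tor_i^U(I,E_\Sigma)=0$ for all $\Sigma$ and all $i\ge1$. There is a finite-dimensional subspace $W\subseteq L$ such that $I$ is free over $U(R)$ for every subalgebra $R$ with $R\cap W=0$.
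\end{lem}

\begin{proof}
Since $\gr I$ is finitely presented, $\gr I=M\otimes_{S(W)}S$ for a finite-dimensional $W$ and a finitely generated graded $S(W)$-module $M$. By Hilbert's syzygy theorem, $\gr I$ has a finite resolution by finitely generated graded free modules. The filtrations are bounded below, so this is the associated graded complex of a filtered free resolution of $I$.

Tensoring the latter with $E_\Sigma$ gives a complete filtered complex. Its associated graded complex is a localisation of the graded resolution. So both are exact in positive degrees.

If $R\cap W=0$, then $M\otimes_{S(W)}S$ is graded free over $S(R)$. A homogeneous basis lifts to a basis of $I$ over $U(R)$.
\end{proof}

\begin{lem}\label{lem:split}
Let $A,B$ be finite matrices over $U$ such that $\ker A=\operatorname{im}B$ over $E$. Suppose that $A$ has a right inverse over $E_{(\varpi)}$ for every homogeneous prime $\varpi\in S$. Then $A$ has a right inverse over $U$.
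\end{lem}

\begin{proof}
Let $Z$ be the cokernel of $A$ over $U$, and let $e$ be the row of its standard generators. Thus $eA=0$. The space $\Omega\ho Z$ is a right $E\ho U$-module, and so a vector space over $E$ through $\Delta$.

Multiplying by $e$ on the second tensor factor, we obtain a row $\alpha=e(\delta A)$ with entries in $\Omega\ho Z$. By \eqref{eq:leibniz}, $\alpha\,\Delta B=0$. Since $\ker A=\operatorname{im}B$ and $A$ is onto over $E$, there is a unique row $\zeta$ with $\alpha=\zeta\,\Delta A$. It equals $\alpha\,\Delta A'$ for every right inverse $A'$ of $A$ over $E$.

By \eqref{eq:charts}, the coefficients of $(\rho\otimes1)\alpha$ lie in $E_f$. For each $\varpi\nmid f$ we may take $A'$ over $E_{(\varpi)}\supseteq E_f$. Hence the coefficients of $(\rho\otimes1)\zeta$ lie in all these rings $E_{(\varpi)}$. By Lemma \ref{lem:rings}(a) they lie in $E_f$. Likewise, the coefficients of $(\rho'\otimes1)\zeta$ lie in $E_g$. Moreover,
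$$(\mu\otimes1)\alpha=(1\otimes e)(\Delta A-1\otimes A)=(1\otimes e)\Delta A,$$
so $(\mu\otimes1)\zeta=1\otimes e$.

Suppose that some $e_i$ is non-zero. Choose a functional $\lambda$ on $Z$ with $\lambda(e_i)=1$, and put $q=(1\otimes\lambda)\zeta_i\in\Omega$. Then $v=\rho q\in E_f^s$ and $v'=\rho'q\in E_g^s$ satisfy $v'=Gv$ and $yv=\mu q=1$. This contradicts Lemma \ref{lem:unit}. So $Z=0$.
\end{proof}

\section{Theorems on Finite Presentability and Undecidability}\label{sec:4}

\subsection{Statement of the Main Results}

\begin{thm}\label{thm:main}
Let $L$ be a finitely generated Lie algebra over any field, linearly discriminated by $F$. Then:
\begin{enumerate}
\item $L$ is finitely presented.
\item The augmentation ideal has a resolution $0\to U^t\to U^m\to I\to0$. In particular $L$ has cohomological dimension at most two.
\item $U(L)$ is left and right coherent.
\item There is a finite-dimensional subspace $W\subseteq L$ such that every subalgebra meeting $W$ trivially has cohomological dimension at most one. In particular $L$ has an ideal of cohomological dimension at most one with finite-dimensional nilpotent quotient.
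\end{enumerate}
\end{thm}

\begin{cor}\label{cor:main}
Over a finite field, these conclusions hold for every finitely generated fully residually free Lie algebra.
\end{cor}

Part 1 is the analogue of the theorem of \cite{KM98,Se}. Part 4 may be compared with Kochloukova's theorem that limit groups are free-by-nilpotent \cite{Ko}. The hypothesis passes to subalgebras, so all finitely generated subalgebras of $L$ are finitely presented as well.

The algorithmic results of \cite{DKR} do not carry over to $F$.

\begin{thm}\label{thm:undec}
Let $k$ be any field and $r\ge2$.
\begin{enumerate}
\item No algorithm decides whether a finite linear system $\sum_jx_j\cdot p_{ij}=c_i$ has a solution in $F$. Here the $p_{ij}$ are associative polynomials and the $c_i$ are Lie polynomials in $a_1,a_2$, all with integer coefficients.
\item The universal theory of $F$ in the language of Lie rings, without constants, is undecidable.
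\end{enumerate}
\end{thm}

\begin{cor}\label{cor:undec}
Over a finite field, the universal closure of $F$ has no recursively enumerable set of axioms, either with or without constants from $F$.
\end{cor}

Kharlampovich and Myasnikov \cite{KM} proved undecidability of general systems with constants in rank at least three, and posed the case of rank two as a problem. Part 1 settles that case. The encoding below is a non-commutative version of their interpretation of a polynomial ring in one variable.

\subsection{Proofs of the Main Results}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}]
We may assume that $L\ne0$. Part 1 is Proposition \ref{prop:fp}.

For part 2, take a resolution of $I$ by finitely generated free modules of least possible length. It exists by Lemma \ref{lem:res}. Suppose that its length is at least two, and write its end as
$$0\longrightarrow U^t\xrightarrow{\ A\ }U^m\xrightarrow{\ B\ }U^l.$$
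By Lemma \ref{lem:res}, this sequence stays exact over $E$ and over each $E_{(\varpi)}$. Over the principal ideal domain $E_{(\varpi)}$ the image of $B$ is free, so $A$ has a left inverse there.

The antipode of $U$ changes leading terms only by signs. By Proposition \ref{prop:micro}, it extends to an anti-automorphism of $E$ preserving every $E_\Sigma$. Transpose $A$ and $B$ and apply the antipode to their entries. The resulting matrices satisfy the hypotheses of Lemma \ref{lem:split}. Hence $A$ has a left inverse over $U$, and $P=\operatorname{coker}A$ satisfies $P\oplus U^t\cong U^m$. We can now replace the displayed sequence by $0\to P\oplus U^t\to U^l\oplus U^t$. This gives a shorter free resolution, a contradiction.

For part 3, elements of a kernel $Q$ whose leading terms generate $\gr Q$ generate $Q$ itself. So $U$ is right coherent by Proposition \ref{prop:syz}. The antipode gives left coherence.

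For part 4, take $W$ from Lemma \ref{lem:res}. If $R\cap W=0$, then $0\to I\to U\to k\to0$ is a free resolution over $U(R)$. Choose $\varphi:L\to F$ injective on $W$, and a nilpotent quotient of $F$ in which $\varphi(W)$ embeds. The kernel of the composite map is the required ideal.

The corollary follows because finite-dimensional spaces over a finite field are finite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:undec}]
Let $\Pi=\langle c_1,\dots,c_l\mid p_j=q_j\rangle$ be a finitely presented monoid with undecidable word problem \cite{Post}. Put $A=k\langle c_0,c_1,\dots,c_l\rangle$. For words $w,w'$ in $c_1,\dots,c_l$, we claim that $w=w'$ in $\Pi$ if and only if
\begin{equation}\label{eq:word}
c_0(w-w')\in\sum_{i=0}^l[c_i,A]+\sum_j(p_j-q_j)A.
\end{equation}
The first sum equals $[A,A]$, and modulo it $c_0u(p_j-q_j)v\equiv(p_j-q_j)vc_0u$. This proves one implication. For the other, define a linear map $A\to k\Pi$ as follows. A word $vc_0u$ with exactly one occurrence of $c_0$ goes to $uv$, and all other words go to zero. This map kills the right-hand side of \eqref{eq:word} and sends $c_0(w-w')$ to $w-w'$.

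Condition \eqref{eq:word} says that an equation
\begin{equation}\label{eq:bimod}
\sum_j(P_ju_j-u_jQ_j)=c_0(w-w'),
\end{equation}
with fixed $P_j,Q_j\in A$, has a solution $u_j\in A$.

Let $H_0$ be the free Lie algebra on $c_0,\dots,c_l,t,s$, graded by the degrees in $t$ and $s$. Let $u\mapsto u^*$ be the antipode of $A$. By Lazard elimination, the components of degrees $(1,0)$ and $(0,1)$ are $t\cdot A$ and $s\cdot A$. Moreover, $u\otimes v\mapsto[t\cdot u,s\cdot v]$ identifies $A\otimes A$ with the component $H_{11}$ of degree $(1,1)$. The map
$$\theta:H_{11}\to A,\qquad[t\cdot u,s\cdot v]\mapsto uv^*,$$
has kernel $\sum_i[H_{11},c_i]$, because this subspace corresponds to the span of the elements $uc_i\otimes v+u\otimes vc_i$.

Consider the following linear system in the unknowns $x_j,x_j',z_{ji},z_i$:
\begin{equation}\label{eq:system}
\begin{aligned}
&[x_j,s]-[t,x_j']=\sum_i[z_{ji},c_i]\quad\text{for all }j,\\
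&\sum_j\big([t\cdot P_j,x_j']-[x_j,s\cdot Q_j^*]\big)=[t\cdot(c_0(w-w')),s]+\sum_i[z_i,c_i].
\end{aligned}
\end{equation}
A solution of \eqref{eq:bimod} gives a solution of \eqref{eq:system} in $H_0$, with $x_j=t\cdot u_j$ and $x_j'=s\cdot u_j^*$. Conversely, take a solution in $H_0$. Let $t\cdot u_j$ and $s\cdot v_j$ be the components of $x_j$ and $x_j'$ of degrees $(1,0)$ and $(0,1)$. Applying $\theta$ to the components of degree $(1,1)$ of the equations gives $v_j^*=u_j$ and \eqref{eq:bimod}.

Now replace the generators of $H_0$ by the polynomials $y_i(a,b)$ of Lemma \ref{lem:summand}. For any non-commuting $a,b\in F$, an $H_0$-linear projection $F\to H_0$ takes solutions of \eqref{eq:system} to solutions. So the system is solvable in $F$ if and only if $w=w'$ in $\Pi$. Taking $a=a_1$ and $b=a_2$ proves part 1. Treating $a,b$ as further unknowns subject to $[a,b]\ne0$ proves part 2.
\end{proof}

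\begin{proof}[Proof of Corollary \ref{cor:undec}]
Over a finite field $F$ is computable, so its existential theory is recursively enumerable. A recursively enumerable set of axioms would make the universal theory recursively enumerable too, and hence decidable.
\end{proof}

\section{Irreducible Algebraic Sets over $F$ and Codimension}\label{sec:5}

We now apply Theorem \ref{thm:main} to algebraic sets, and show that neither the bound on cohomological dimension nor the assumption on the field can be improved.

\subsection{Radicals and Coordinate Algebras}

\begin{thm}\label{thm:coord}
Let $k$ be finite and let $Y\subseteq F^n$ be an irreducible algebraic set. Then $\Gamma(Y)$ has all the properties listed in Theorem \ref{thm:main}. In particular, $\Rad(Y)$ is a finitely generated ideal of $F[x]$.
\end{thm}

\begin{proof}
Combine Lemma \ref{lem:irr} with Theorem \ref{thm:main}. Finite presentability does not depend on the choice of a finite generating set.
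\end{proof}

In the next two examples $F$ has basis $a,b$.

\begin{expl}[cohomological dimension two occurs]
Let
$$L=\langle a,b,x,y\mid[x,a]+[y,b]=0\rangle.$$
Put $b_i=b\cdot a^i$. The defining equation has the known solutions (compare \cite{RS,KM})
$$x_n=-\sum_{i=0}^{n-1}(-1)^i[b_{2n-1-i},b_i],\qquad y_n=b_{2n}\qquad(n\ge1).$$
They define $F$-homomorphisms $\varphi_n:L\to F$. We show that for each $m$ and all large $n$, the map $\varphi_n$ is injective on the elements of word length at most $m$. This is clear for $m=1$, and we proceed by induction.

Let $w\ne0$ have length at most $m$, and suppose that $\varphi_n(w)=0$. In $U(L)$ write
$$w=xp+yp'+aq+bq',$$
where the coefficients have length less than $m$ and $\nu(p,p')$ is minimal. If $p=p'=0$, then by PBW $w$ lies in the subalgebra generated by $a,b$, on which $\varphi_n$ is injective. So $(p,p')\ne0$. By minimality and the relation $xa+yb=ax+by$, its leading term $(\bar p,\bar p')$ is not a multiple of $(a,b)$. Thus $b\bar p-a\bar p'\ne0$.

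Let $\xi=(\partial_bx_n,\partial_by_n)$. Since $\partial_by_n=a^{2n}$, we have $\nu(\xi)\ge2n$. Also
$$\xi\binom ab=y_n,\qquad\xi\binom{\varphi_n(p)}{\varphi_n(p')}=-\varphi_n(q').$$
For $2n\ge m$, taking leading terms gives $\varphi_n(b\bar p-a\bar p')=0$. This polynomial involves only elements of length less than $m$. For large $n$ this contradicts the induction hypothesis.

So $L$ is the coordinate algebra of an irreducible subset of $F^2$. Hopf's formula gives $H_2(L,k)\ne0$, so $L$ has cohomological dimension two.
\end{expl}

\begin{expl}[infinite fields]
Let $k$ be infinite, and let $Y=ka$ be the solution set of $[x,a]=0$. Its proper algebraic subsets are finite. So $Y$ is irreducible and $\Gamma(Y)$ is fully residually free. We show that $\Gamma(Y)$ is not finitely presented.

Grade $T=F[x]/([x,a])$ by degree in $b$. Then
$$T_0=ka+kx,\qquad T_1=b\cdot k[a,x],\qquad T_2=\Lambda^2T_1.$$
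The kernel $J$ of $T\to\Gamma(Y)$ is homogeneous, both for this grading and for word length. The substitutions $x=\lambda a$ show that $J_0=J_1=0$. If $J$ were a finitely generated ideal, $J_2$ would therefore be a finitely generated $k[a,x]$-module. Its component of length $m+2$ would have dimension $O(m)$.

However, the dimension of the corresponding component of $T_2$ grows like $m^3$. Its image in $\Gamma(Y)$ embeds in the span of the elements $\lambda^j[b_i,b_{m-i}]$, $0\le i,j\le m$, and so has dimension $O(m^2)$. This is a contradiction.
\end{expl}

\subsection{Codimension}

In \cite{DKR} the dimension of an irreducible set is the rank of a module. Over $F$ a natural module is the \emph{conormal module}
$$N(Y)=\Rad(Y)/[\Rad(Y),\Rad(Y)]$$
over $U=U(\Gamma(Y))$. Its rank is the rank of the Jacobian matrix of the equations of $Y$. We make no claim that it measures the length of chains of irreducible sets.

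\begin{thm}
Let $k$ be finite and let $Y\subseteq F^n$ be irreducible. Then $N(Y)$ is a finitely generated stably free module of some rank $c$ with $0\le c\le n$. Moreover, $c=0$ if and only if $Y=F^n$, and $c=n$ if and only if $Y$ is a point.
\end{thm}

\begin{proof}
We use the notation of Section \ref{sec:3} for $L=\Gamma(Y)$. The Magnus embedding \cite{Bah} gives an exact sequence
$$0\to N(Y)\to U^{r+n}\to I\to0.$$
By Theorem \ref{thm:main} and Schanuel's lemma, $N(Y)$ is finitely generated and stably free. By Lemma \ref{lem:res}, its rank is $c=r+n-\dim_E\Omega$.

If $c=0$, the $E$-span of $N(Y)$ in $E^{r+n}$ is zero, so $N(Y)=0$. Since $F[x]$ is residually nilpotent, $\Rad(Y)=0$ and $Y=F^n$. Conversely, $F^n$ has zero radical. Indeed, take Lie elements whose leading words are $a_1^2a_2^{m+i}a_1a_2^{m+n-i}$, $1\le i\le n$, and substitute them for the $x_i$. For large $m$, the distinct monomials of any fixed element of $U(F[x])$ then acquire distinct leading words.

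Next we show that $da_1,\dots,da_r$ are independent. Suppose that $\sum(da_i)q_i=0$ with $q_i\in D$. Choose $h$ in Lemma \ref{lem:spec} so that the non-zero $q_i$ are units in $E_h$. By Lemma \ref{lem:irr}, some $F$-homomorphism $\varphi$ has $\varphi(h)\ne0$. The columns $\partial a_i$ form the standard basis, so all $\varphi(q_i)$ vanish. Hence all $q_i$ vanish. Thus $\dim_E\Omega\ge r$ and $c\le n$.

Suppose that $c=n$. Then $dx_j=\sum_i(da_i)q_{ij}$ with $q_{ij}\in D$. Choose $C\ge0$ bounding all $\nu(q_{ij})$. By Lemma \ref{lem:spec}, there is a finite-dimensional $W\subseteq L$ such that
$$\partial_i\varphi(x_j)=\varphi(q_{ij})$$
for every $F$-homomorphism $\varphi$ injective on $W$. For such $\varphi$, the element $\varphi(x_j)$ lies in $F\cap\sum a_iU(F)_C$. This is a finite set by Lemma \ref{lem:koszul}. So $Y$ is the union of finitely many points and of the finitely many proper algebraic subsets defined by the non-zero elements of $W$. Being irreducible, it is a point. Conversely, if $Y$ is a point, then $L=F$ and $\dim_E\Omega=r$.
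\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} A. Altassan, R. St\"ohr, \emph{On linear equations in free Lie algebras}, J. Algebra 349 (2012), 329--341.

\bibitem{AVV} M. J. Asensio, M. Van den Bergh, F. Van Oystaeyen, \emph{A new algebraic approach to microlocalization of filtered rings}, Trans. Amer. Math. Soc. 316 (1989), 537--553.

\bibitem{Bah} Yu. A. Bahturin, \emph{Identical Relations in Lie Algebras}, VNU Science Press, 1987.

\bibitem{Co61} P. M. Cohn, \emph{On the embedding of rings in skew fields}, Proc. London Math. Soc. (3) 11 (1961), 511--530.

\bibitem{Co06} P. M. Cohn, \emph{Free Ideal Rings and Localization in General Rings}, Cambridge University Press, 2006.

\bibitem{DKR} E. Yu. Daniyarova, I. V. Kazachkov, V. N. Remeslennikov, \emph{Algebraic geometry over free metabelian Lie algebra II: finite field case}, arXiv:0710.3872.

\bibitem{DMR} E. Daniyarova, A. Myasnikov, V. Remeslennikov, \emph{Algebraic geometry over algebraic structures II: foundations}, arXiv:1002.3562.

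\bibitem{DR} E. Yu. Daniyarova, V. N. Remeslennikov, \emph{Bounded algebraic geometry over a free Lie algebra}, Algebra and Logic 44 (2005), 148--167.

\bibitem{EG} D. Eisenbud, S. Goto, \emph{Linear free resolutions and minimal multiplicity}, J. Algebra 88 (1984), 89--133.

\bibitem{vdE} A. van den Essen, \emph{Algebraic micro-localization}, Comm. Algebra 14 (1986), 971--1000.

\bibitem{JL} A. Jaikin-Zapirain, M. Linton, \emph{On the coherence of one-relator groups and their group algebras}, Ann. of Math. 201 (2025).

\bibitem{Kaz} I. Kazachkov, \emph{Algebraic geometry over Lie algebras}, arXiv:math/0605248.

\bibitem{KM98} O. Kharlampovich, A. Myasnikov, \emph{Irreducible affine varieties over a free group, I and II}, J. Algebra 200 (1998), 472--516 and 517--570.

\bibitem{KM} O. Kharlampovich, A. Myasnikov, \emph{Undecidability of equations in free Lie algebras}, arXiv:1708.07419.

\bibitem{Ko} D. H. Kochloukova, \emph{On subdirect products of type $FP_m$ of limit groups}, J. Group Theory 13 (2010), 1--19.

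\bibitem{Li} A. I. Lichtman, \emph{Valuation methods in division rings}, J. Algebra 177 (1995), 870--898.

\bibitem{Post} E. L. Post, \emph{Recursive unsolvability of a problem of Thue}, J. Symbolic Logic 12 (1947), 1--11.

\bibitem{RS} V. Remeslennikov, R. St\"ohr, \emph{The equation $[x,u]+[y,v]=0$ in free Lie algebras}, Internat. J. Algebra Comput. 17 (2007).

\bibitem{Reu} C. Reutenauer, \emph{Free Lie Algebras}, Oxford University Press, 1993.

\bibitem{Se} Z. Sela, \emph{Diophantine geometry over groups I: Makanin--Razborov diagrams}, Publ. Math. IH\'ES 93 (2001), 31--105.

\end{thebibliography}

\end{document}
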